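\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xcolor}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\setlist[enumerate,1]{label={(\arabic*)},leftmargin=*}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newtheorem*{quest*}{Question}
\newtheorem*{warn*}{Warning}
\newtheorem*{convs*}{Conventions}

\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
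\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Catperf}{\mathrm{Cat}^{\mathrm{perf}}_\infty}
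\newcommand{\Eone}{\mathbf{E}_1}
\newcommand{\Etwo}{\mathbf{E}_2}
\newcommand{\Einf}{\mathbf{E}_\infty}
\newcommand{\ho}{\mathrm{h}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}{[1/p]}
\definecolor{DefColor}{rgb}{0.6,0.15,0.25}
\newcommand{\mdef}[1]{\textcolor{DefColor}{#1}}

\title{The K-Theory of Type $n$ Spectra away from $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, after inverting $p$, the algebraic $\K$-theory of the category of finite $p$-local spectra of type at least $n$. For every prime $p$ and every $n\geq 1$ it is the $\K$-theory of $\bbF_p$. This was known for $n\leq 2$. The main step is a $\K$-theoretic relative of the nilpotence theorem: on stable categories whose objects are killed by powers of $p$, the invariant $\K\ip$ is unchanged by tensoring with $\MU$. We prove this by resolving stable $\K$-theory by additive $\K$-theory, the device which underlies Levin's purity theorem for $\mathrm L$-theory. We deduce that $\K\ip$ cannot tell $L_n^f$ from $L_n$, and that Waldhausen's chromatic convergence conjecture holds at every prime other than $p$.
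\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$. The Morava $K$-theories sort the finite $p$-local spectra into a descending chain of subcategories.

\begin{defn}
A finite $p$-local spectrum $X$ has \mdef{type $\geq n$} if $K(i)\otimes X\simeq 0$ for all $i<n$. We write $\calC_n$ for the stable $\infty$-category of such spectra, so that $\calC_0=\Perf(\bbS_{(p)})$.
\end{defn}

Hopkins and Smith \cite{HS98} proved that the $\calC_n$ are the only nonzero thick subcategories of $\calC_0$. A finer structure appears when retracts are not allowed. By Thomason \cite{Tho97}, the triangulated subcategories with thick closure $\calC_n$ correspond to the subgroups of $\K_0(\calC_n)$. The study of these subcategories goes back to Adams; see \cite{Che06}. The higher $\K$-groups entered with Waldhausen \cite{Wal84}, who proposed to analyse the $\K$-theory of the sphere along the chromatic tower. In present-day notation there are fibre sequences
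\begin{equation}\label{eqn: waldhausen}
\K(\calC_{n+1})\to \K(\bbS_{(p)})\to \K(L_n^f\bbS),
\end{equation}
and his programme has two parts: to identify the terms, and to show that the tower converges.

\begin{quest*}
What is $\K(\calC_n)$? In particular, what is the Grothendieck group of $\calC_n$?
\end{quest*}

\begin{conj*}[Chromatic Convergence]
The map $\K(\bbS_{(p)})\to\lim_n\K(L_n\bbS)$ is an equivalence, and likewise with $L_n^f$ in place of $L_n$.
\end{conj*}

For $n=1$ the question concerns only the connective rings $\bbS_{(p)}$ and $\mathbb Q$. Levy \cite{Levy22} answered it for $n=2$, by extending trace methods to the $K(1)$-local sphere and using the telescope conjecture at height one. For $n\geq3$ we know of no earlier determination even of the rank of $\K_0(\calC_n)$. Here the $T(n-1)$-local category intervenes, and the telescope conjecture is false for it \cite{BHLS23}. As for convergence, McClure and Staffeldt \cite{MS93} treated the connective covers of the rings $L_n\bbS$. Blumberg, Mandell and Yuan \cite{BMY} showed that, $p$-locally, the map to $\lim_n\K(L_n^f\bbS)$ is the inclusion of a summand.

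In this article we settle both problems, at all heights, after inverting $p$.

\subsection{Recollections}

Let $\Catperf$ be the category of small idempotent complete stable categories, with its usual tensor product. For a ring spectrum $R$ we abbreviate $\calC\otimes\Perf(R)$ to $\calC\otimes R$. We write $\K$ for nonconnective $\K$-theory and $\K_{\geq0}$ for its connective cover. The following facts will be used throughout.

\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} $\K$ is additive on cofibre sequences of exact functors, preserves filtered colimits, and takes Karoubi sequences to fibre sequences \cite{BGT13}. Tensoring with a fixed category preserves Karoubi sequences. Killing a set of compact objects in a compactly generated stable category gives a Karoubi sequence on compact objects \cite{Nee92}.
\item\label{K2} $\K_i(\calC)$ is naturally a retract of $\K_{i+1}(\calC\otimes\bbS[\bbZ])$, by the fundamental theorem \cite{Sau23}.
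\item\label{K3} If $R$ is connective, then $\K_{\geq0}(R)$ is the group completion of the space of finitely generated projective $R$-modules, and $\K_i(R)\cong\K_i(\pi_0R)$ for $i\leq0$ \cite[Section 9]{BGT13}.
\item\label{K4} If $\calC$ has a bounded t-structure, then $\K_{\geq0}(\calC)$ is the Quillen $\K$-theory of its heart \cite{Bar15}.
\end{enumerate}

\begin{defn}
An additive category is \mdef{$p$-nilpotent} if the identity of each object is killed by some power of $p$.
\end{defn}

\begin{exam}
The category $\calC_n$ is $p$-nilpotent for $n\geq1$. If $\calC\in\Catperf$ is $p$-nilpotent, then so are $\calC\otimes\calD$ for every $\calD$ and the terms $S_q\calC$ of Waldhausen's construction. For any ring spectrum $R$ there is a Karoubi sequence
\begin{equation}\label{eqn: invert p}
\calC_1\otimes R\to\Perf(R)\to\Perf(R\ip).
\end{equation}
\end{exam}

\subsection{Main Results}

Our method comes from Levin's work on chromatic purity in $\mathrm L$-theory \cite[Sections 2.2 and 3]{Lev25}, which builds on \cite[Proposition 3.6]{LMMT24}. There an invariant of a stable category is written as a geometric realisation of invariants of additive categories. These are governed by connective rings, on which the invariant of interest is truncating. Levin uses the resolution to show that a \emph{spectrum} vanishes, because each term does. We use it to show that a family of \emph{operations} vanishes. Since $\K\ip$ is truncating on $p$-nilpotent additive categories, this can be checked on one object at a time, in a homotopy category.

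\begin{thmx}[Type $n$ Spectra]\label{thm: A}
For every prime $p$ and every $n\geq1$ there is an equivalence
\[
\K(\calC_n)\ip\simeq\K(\bbF_p)\ip.
\]
The map $\K(\calC_{n+1})\ip\to\K(\calC_n)\ip$ induced by the inclusion is nullhomotopic.
\end{thmx}

By Quillen's calculation \cite{Qui72}, the group $\K_i(\calC_n)\ip$ is therefore $\bbZ\ip$ for $i=0$, is $\bbZ/(p^j-1)$ for $i=2j-1>0$, and vanishes otherwise. The reason that no knowledge of telescopic homotopy groups is needed is the next theorem.

\begin{thmx}[Invariance under Complex Bordism]\label{thm: B}
If $\calC\in\Catperf$ is $p$-nilpotent, then $\K(\calC)\ip\to\K(\calC\otimes\MU)\ip$ is an equivalence.
\end{thmx}

Both are proved in Section \ref{section: proofs}. We give their consequences here. Let $E$ be a Morava $E$-theory of height $n\geq1$. For $X\in\calC_n$ the $E_0$-modules $E_0X$ and $E_1X$ have finite length, and
\[
\chi_n(X)=\length E_0X-\length E_1X
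\]
defines a homomorphism $\chi_n\colon\K_0(\calC_n)\to\bbZ$; compare \cite{HSt99}. By \cite{HS98} there are generalised Moore spectra $V=\bbS/(p^{i_0},v_1^{i_1},\dots,v_{n-1}^{i_{n-1}})$ in which every $i_j$ is a power of $p$. Fix one.

\begin{thmx}[Euler Characteristics]\label{thm: C}
The kernel and cokernel of $\chi_n$ are $p$-power torsion. For each $X\in\calC_n$ there is an $r$ such that the sum of $p^r$ copies of $X$ can be built from $V$ by shifts and cofibres, without taking retracts.
\end{thmx}
\begin{proof}
We have $\chi_n(V)=i_0\cdots i_{n-1}$, a power of $p$. So $\chi_n\ip$ is a surjection from $\K_0(\calC_n)\ip\cong\bbZ\ip$ to $\bbZ\ip$. It is thus an isomorphism, and $[V]$ generates its source. The triangulated subcategory generated by $V$ has thick closure $\calC_n$. By \cite{Tho97} it consists of the objects with class in $\bbZ\cdot[V]$, and this subgroup contains $p^r[X]$ for large $r$.
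\end{proof}

\begin{thmx}[Telescopes]\label{thm: D}
For every ring spectrum $R$ and $n\geq0$, the map $\K(L_n^fR)\ip\to\K(L_nR)\ip$ is an equivalence. For $n\geq1$ we have
\begin{align*}
\K(L_n^f\bbS)\ip\simeq\K(L_n\bbS)\ip&\simeq\big(\K(\bbZ_{(p)})\oplus\Sigma\K(\bbF_p)\big)\ip,\\
\K(\Sp_{T(n)}^\omega)\ip\simeq\K(\Sp_{K(n)}^\omega)\ip&\simeq\big(\K(\bbF_p)\oplus\Sigma\K(\bbF_p)\big)\ip.
\end{align*}
\end{thmx}
\begin{proof}
The functors $L_n^f$ and $L_n$ are smashing and agree on $\MU$ \cite{Rav92,Hov95}. So $L_n^fR\otimes\MU\simeq L_nR\otimes\MU$. By Theorem \ref{thm: B}, the functor $\calC_m\otimes L_n^fR\to\calC_m\otimes L_nR$ is then an equivalence on $\K\ip$ for all $m\geq1$. Both rings become $R\otimes\mathbb Q$ on inverting $p$, so the case $m=1$ and \eqref{eqn: invert p} give the first claim. The case $m=n$, $R=\bbS$ compares $\Sp^\omega_{T(n)}$ with $\Sp^\omega_{K(n)}$.

The spectra $\K(L_n^f\bbS)$ and $\K(\Sp_{T(n)}^\omega)$ are the cofibres of the maps from $\K(\calC_{n+1})$ to $\K(\calC_0)$ and to $\K(\calC_n)$. After inverting $p$ both maps are null, by Theorem \ref{thm: A}. Finally $\K(\bbS_{(p)})\ip\simeq\K(\bbZ_{(p)})\ip$ by \ref{K3} and Lemma \ref{lem: nil} below.
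\end{proof}

\begin{thmx}[Convergence away from $p$]\label{thm: E}
The map $\K(\bbS_{(p)})\ip\to\lim_n\big(\K(L_n\bbS)\ip\big)$ is an equivalence. For every prime $\ell\neq p$, the map $\K(\bbS_{(p)})\to\lim_n\K(L_n\bbS)$ is an $\ell$-adic equivalence. The same holds for $L_n^f$.
\end{thmx}
\begin{proof}
By Theorem \ref{thm: D} it is enough to treat $L_n^f$. After inverting $p$, the fibres in \eqref{eqn: waldhausen} form a tower with null transition maps, so their limit vanishes. Reduction modulo $\ell$ commutes with limits and is insensitive to inverting $p$.
\end{proof}

\begin{warn*}
Theorem \ref{thm: A} is false integrally: Levy \cite{Levy22} found an infinite family of $2$-torsion classes in $\K_0(\calC_2)$ at $p=2$. We do not determine the $p$-torsion in $\K_*(\calC_n)$, and we do not prove the $p$-adic part of the convergence conjecture.
\end{warn*}

\begin{convs*}
Categories are $\infty$-categories and rings are $\Eone$-rings. Modules are right modules. We write $\ho\calC$ for the homotopy category and $[x,y]$ for its morphism sets. A \mdef{filtered spectrum} is an object of $\Fil=\Fun((\bbZ,\leq),\Sp)$, with Day convolution. Its twists are $M(i)_j=M_{i+j}$, and $z\colon M(-1)\to M$ is the structure map. Inverting $z$ gives $\colim M$, and $M/z$ is the associated graded $\gr M$; see \cite[Section 3]{Lur15}. The index $j$ is called the \mdef{weight}. For a filtered ring $\fB$, the category $\Perf(\fB)$ consists of the compact filtered modules.
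\end{convs*}

\section{Additive K-Theory}\label{section: additive}

\subsection{Additive Categories and Nilpotent Ideals}

\begin{defn}
The \mdef{additive $\K$-theory} $\K^\oplus(\calA)$ of a small additive category $\calA$ is the group completion of the core $\calA^\simeq$ under direct sum, regarded as a connective spectrum.
\end{defn}

This functor preserves filtered colimits. Hence each class in $\pi_*\K^\oplus(\calA)$ comes from some $\add(x)$, the full subcategory of summands of finite sums of copies of an object $x$. The next lemma is a version of an argument of Waldhausen \cite{Wal78}.

\begin{lem}\label{lem: nil}
Let $F\colon\calA\to\calA'$ be an additive functor. Suppose that $\ho F$ is full and essentially surjective, and that any composite of two morphisms killed by $\ho F$ is zero. Suppose also that the fibres of the maps $\Map(x,y)\to\Map(Fx,Fy)$ have $p$-power torsion homotopy groups in all degrees $\geq 0$. Then $\K^\oplus(F)\ip$ is an equivalence.
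\end{lem}
\begin{proof}
The functor $\ho F$ is conservative and bijective on isomorphism classes. So the fibres of $\calA^\simeq\to\calA'^\simeq$ are those of the maps $B\Aut(x)\to B\Aut(Fx)$, and they are connected. The loop space of such a fibre $\Phi$ is the fibre of $\End(x)\to\End(Fx)$ over the identity. Thus $\pi_j\Phi$ is $p$-power torsion for $j\geq2$. The group $\pi_1\Phi$ is an extension of $1+\ker(\pi_0F)$ by $\operatorname{coker}(\pi_1F)$, and both are abelian and $p$-power torsion. It follows that $\Phi$ is $\bbZ\ip$-acyclic.

So $\calA^\simeq\to\calA'^\simeq$ is a $\bbZ\ip$-homology equivalence. The same is then true of the iterated bar constructions, and of the connective spectra which they form.
\end{proof}

\begin{cor}\label{cor: arrows}
Let $\calP$ be a $p$-nilpotent stable category and $\calE\subseteq\Fun([1],\calP)$ a full additive subcategory. Let $W,Z\colon\calA\to\calE$ be additive functors which become naturally isomorphic as functors to $\Fun([1],\ho\calP)$. Then $W$ and $Z$ induce homotopic maps on $\K^\oplus\ip$.
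\end{cor}
\begin{proof}
Let $\overline\calE\subseteq\Fun([1],\ho\calP)$ be the full subcategory on the objects of $\calE$. It suffices to check that Lemma \ref{lem: nil} applies to $\calE\to\overline\calE$. This functor is full, because homotopy commutative squares lift, and the torsion condition is clear. An arrow $f\colon x_0\to x_1$ lies in a cofibre sequence $(0\to x_1)\to f\to(x_0\to0)$. A morphism out of $f$ with null components factors through $(x_0\to0)$. A morphism into $f$ with null components becomes null in $(x_0\to0)$. So two such morphisms compose to zero.
\end{proof}

For a small additive category $\calA$, let $\Perf(\calA)$ be the category of compact additive presheaves of spectra on $\calA$.

\begin{cor}\label{cor: truncating}
The map $\K(\calC_1\otimes\Perf(\calA))\ip\to\K(\calC_1\otimes\Perf(\ho\calA))\ip$ is an equivalence.
\end{cor}
\begin{proof}
Passing to filtered colimits, we may assume that the functor in question is $\calC_1\otimes R\to\calC_1\otimes\pi_0R$ for a connective ring $R$. Put $R'=\pi_0R\times_{\pi_0R\ip}R\ip$. The map $R\to R'$ is an isomorphism on $\pi_0$ and has $p$-power torsion fibre. By Lemma \ref{lem: nil} and \ref{K3} it is an equivalence on $\K\ip$. Since $R\ip\simeq R'\ip$, the sequence \eqref{eqn: invert p} shows that $\calC_1\otimes R\to\calC_1\otimes R'$ is one too. Finally, $p$ acts invertibly on the fibre of $R'\to\pi_0R$, so $\calC_1\otimes R'\simeq\calC_1\otimes\pi_0R$.
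\end{proof}

\subsection{Resolving Stable K-Theory}

The following is the resolution used in \cite{LMMT24}, and in Hermitian form in \cite{Lev25}.

\begin{lem}\label{lem: resolution}
For $\calC\in\Catperf$ there is a natural equivalence $\Sigma\K_{\geq0}(\calC)\simeq|\K^\oplus(S_\bullet\calC)|$.
\end{lem}
\begin{proof}
By \cite{Wal85}, the infinite loop space of the left side is $|(S_\bullet\calC)^\simeq|$, with the $\Einf$-structure given by direct sum. This monoid is connected, so it is its own group completion. Realisations of $\Einf$-monoids are computed in spaces, and group completion preserves colimits.
\end{proof}

We will apply it through the next criterion. Its first hypothesis concerns the realisation, where additivity is available. Its second concerns the individual terms.

\begin{prop}\label{prop: criterion}
Let $\iota\colon\calD\to\calN$ and $\Gamma\colon\calN\to\calD$ be functors in $\Catperf$ with $\Gamma\iota\simeq\id$. Suppose given an exact functor $\Psi_N\colon\calN\to\calN$ for each power $N$ of $p$, such that:
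\begin{enumerate}
\item for $x\in\K_i(\calN)$ with $i\geq0$, the class $\Psi_Nx-Nx$ lies in the image of $\iota$;
\item for every $q$ and every $y\in\pi_*\K^\oplus(S_q\calN)\ip$ with $\Gamma y=0$, there is an $N$ with $\Psi_Ny=0$.
\end{enumerate}
Then $\iota\colon\K_i(\calD)\ip\to\K_i(\calN)\ip$ is an isomorphism for $i\geq0$.
\end{prop}
\begin{proof}
Let $Y_\bullet$ be the fibre of $\Gamma\colon\K^\oplus(S_\bullet\calN)\ip\to\K^\oplus(S_\bullet\calD)\ip$. It maps by an equivalence to the cofibre of $\iota$. Including, applying $\Psi_N$ and projecting therefore defines an endomorphism $\phi_N$ of $Y_\bullet$. By Lemma \ref{lem: resolution} we must show $|Y_\bullet|\simeq0$, and by (1) the map $\phi_N$ acts on $\pi_*|Y_\bullet|$ as multiplication by $N$.

Let $F_q\subseteq\pi_m|Y_\bullet|$ be the image of the $q$-skeleton. This is an exhaustive filtration by $\bbZ\ip$-submodules with $F_{-1}=0$, and $F_q/F_{q-1}$ is naturally a subquotient of $\pi_{m-q}Y_q$. By (2), each element of $F_q/F_{q-1}$ is killed by some $\phi_N$. But $\phi_N$ acts invertibly, so $F_q=F_{q-1}$ for all $q$.
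\end{proof}

\section{Applications to the Chromatic Filtration}\label{section: applications}

Theorem \ref{thm: B} will follow from a general statement about filtered rings. Let $\bbS[b]$ be the free graded ring on a class $b$ of weight $1$ and \emph{even} degree $d$.

\begin{thm}\label{thm: filtered}
Let $\fB$ be a filtered ring with $\fB_j=0$ for $j<0$, and put $A=\fB_0$ and $B=\colim\fB$. Suppose that $\gr\fB\simeq A\otimes\bbS[b]$ as graded rings. Then for every $p$-nilpotent $\calC\in\Catperf$ the map
\[
\K(\calC\otimes A)\ip\to\K(\calC\otimes B)\ip
\]
is an equivalence.
\end{thm}

\begin{rem}
For discrete regular noetherian $A$ and $d=0$, Quillen's theorem on filtered rings \cite[Section 6]{Qui73} gives $\K(A)\simeq\K(B)$ integrally. For $B=A[b]$ the statement is of the kind proved by Stienstra \cite{Sti82} and Weibel \cite{Wei81}: the groups $N\K_*$ of a ring in which $p$ is nilpotent are $p$-power torsion. In general $p$ must be inverted already on $\K_0$. For example, adjoining $\partial/\partial x$ to $\bbF_p[x]/(x^p)$ gives the ring of $p\times p$ matrices over a polynomial ring.
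\end{rem}

The classical proofs for $N\K_*$ use Frobenius and Verschiebung operations, following Farrell \cite{Far77}. We have neither a grading on $B$ nor a Frobenius map, and proceed as follows.

\begin{proof}[Proof Strategy for Theorems \ref{thm: A} and \ref{thm: B}]\let\qed\relax\hfill
\begin{enumerate}
\item We compactify $\Perf(B)$ to a projective line over $A$. The problem becomes one about the category $\calN$ of objects supported at infinity.
\item The $N$-th power $w^N$ of the equation of the diagonal defines an operation $\Psi_N$ on $\calN$, which is essentially multiplication by $N$ on $\K$-theory.
\item On any single object, $w^N$ agrees with $z^N$ for a suitable power $N$ of $p$. This replaces the identity $(z-z')^N=z^N$, valid in characteristic $p$ when $z'^N=0$.
\item The additive resolution turns this into Theorem \ref{thm: filtered}. We apply that theorem along Ravenel's tower from $\bbS$ to $\MU$.
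\item Over $\MU$ we pass to a connective filtered model, where $\K\ip$ is truncating, and finish by d\'evissage.
\end{enumerate}
\end{proof}

Step (1) is the next proposition. It adapts the usual theory of noncommutative projective lines \cite{Bei78,AZ94}, and is proved in Appendix \ref{appendix: line}.

\begin{prop}\label{prop: line}
Let $\fB$ be as in Theorem \ref{thm: filtered}. There is a category $\calP\in\Catperf$ with an action of the compact filtered spectra, and hence with twists $M(j)$ and a natural map $z\colon M(-1)\to M$. There is also a fully faithful exact functor $-\otimes\calO\colon\Perf(A)\to\calP$ with a right adjoint $\Gamma$. Put
\[
\tau M=\Sigma^dM(-1),\qquad \iota X=(X\otimes\calO)/z,
\]
and let $\calN\subseteq\calP$ be the thick subcategory generated by the objects $\iota X$. These data have the following properties.
\begin{enumerate}
\item The objects $X\otimes\calO$ and $X\otimes\calO(-1)$ generate $\calP$, and $\Gamma(X\otimes\calO(-1))=0$. In particular $\Gamma\iota\simeq\id$.
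\item There is a Karoubi sequence $\calN\to\calP\to\Perf(B)$, in which $X\otimes\calO$ maps naturally to $X\otimes_AB$.
\item There is a natural equivalence $\theta_0\colon\iota X\to\tau\iota X$.
\item There is a natural cofibre sequence
\[
\Gamma(\tau M)\otimes\calO(-1)\xrightarrow{\ w\ }\Gamma M\otimes\calO\to M.
\]
For $M=\iota X$ we have $w\circ(\Gamma\theta_0\otimes\calO(-1))\simeq z$, naturally in $X$.
\item Let $\calC\in\Catperf$ and $X,Y\in\calC\otimes A$. On the group $[\iota X,\iota Y]$ of morphisms in $\calC\otimes\calP$, the automorphism $T(f)=\theta_0^{-1}\circ\tau(f)\circ\theta_0$ satisfies $(T-1)^2=0$.
\end{enumerate}
\end{prop}

We write $\calP_\calC=\calC\otimes\calP$ and $\calN_\calC=\calC\otimes\calN$, and keep the names of all functors and natural transformations. Properties (1)--(4) persist after tensoring with $\calC$.

For $j\geq0$ let $H_j(M)=\Gamma(\tau^jM)\otimes\calO(-j)$. Applying (4) to $\tau^jM$ and twisting gives natural cofibre sequences
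\begin{equation}\label{eqn: jets}
H_{j+1}(M)\to H_j(M)\to(\tau^jM)(-j).
\end{equation}
Let $w^N\colon H_N\to H_0$ be the composite of $N$ of the left-hand maps.

\subsection{Periodicity at Infinity}

The induction in the next proof is modelled on the treatment of $v_n$-self maps in \cite{HS98}.

\begin{prop}\label{prop: periodicity}
Let $\calC$ be $p$-nilpotent and $M\in\calN_\calC$. There are a power $N$ of $p$ and an isomorphism $\theta\colon M\to\tau^NM$ such that, in $\ho\calP_\calC$,
\begin{enumerate}
\item $\tau^N(f)\circ\theta=\theta\circ f$ for every $f\in[M,M]$, and
\item $w^N\circ(\Gamma\theta\otimes\calO(-N))=z^N$ as maps $\Gamma M\otimes\calO(-N)\to\Gamma M\otimes\calO$.
\end{enumerate}
\end{prop}
\begin{proof}
Call an isomorphism $\theta\colon M\to\tau^NM$, with $N$ a power of $p$, a \mdef{periodicity} of period $N$. Put $\theta^1=\theta$ and $\theta^r=\tau^{(r-1)N}\theta\circ\theta^{r-1}$. The \mdef{iterates} of $\theta$ are the periodicities $\theta^r$ with $r$ a power of $p$.

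Periodicities $\theta$ on $M$ and $\theta'$ on $M'$ of the same period act on $[M,M']$ by $T(f)=\theta'^{-1}\circ\tau^N(f)\circ\theta$. Passing to $r$-th iterates replaces $T$ by $T^r$. We call $(M,\theta)$ \mdef{compatible} with $(M',\theta')$ if for each $j\in\bbZ$ there are iterates of a common period for which $T$ is the identity on $[\Sigma^jM,M']$. Each such group is killed by some $p^a$, so
\begin{equation}\label{eqn: unipotent}
(T-1)^2=0\quad\text{implies}\quad T^{p^a}=1+p^a(T-1)=1.
\end{equation}

Next, put $X=\Gamma M$ and consider the graded ring $\bigoplus_{j\geq0}[X\otimes\calO(-j),X\otimes\calO]$. The product is $f\cdot g=f\circ g(-j)$ for $f$ of degree $j$. By naturality, $z$ is central in this ring. Let $u(\theta)=w^N\circ(\Gamma\theta\otimes\calO(-N))$, an element of degree $N$. We have $w_M^{N+N'}=w_M^N\circ w^{N'}_{\tau^NM}(-N)$. Naturality of $w^{N'}$ along $\theta$, for $N'=(r-1)N$, then gives $u(\theta^r)=u(\theta)\cdot u(\theta^{r-1})$. Hence
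\begin{equation}\label{eqn: u}
u(\theta^r)=u(\theta)^r.
\end{equation}
We call $(M,\theta)$ \mdef{tame} if $u(\theta^r)=z^{rN}$ for some iterate, and hence for all later ones.

Let $\mathfrak S$ be the smallest class of pairs $(M,\theta)$ which contains the generators $(\iota X,\theta_0)$ and is closed under the following operations:
\begin{itemize}
\item passing to iterates, to shifts, and to direct summands preserved by $\theta$;
\item forming $M=\cofib(f)$ for a $T$-fixed map $f\colon M'\to M''$ between members of the same period, with any $\theta$ which completes $(\theta',\theta'')$ to a morphism of exact triangles.
\end{itemize}

\emph{Any two members of $\mathfrak S$ are compatible.} For two generators this follows from Proposition \ref{prop: line}(5) and \eqref{eqn: unipotent}. Compatibility with a fixed pair, in either variable, is preserved by the operations. Only cofibres need an argument. There the group in question is the middle term of a $T$-equivariant exact sequence, and after iterating $T$ is the identity on the two outer terms. So $(T-1)^2=0$ on the middle term, and \eqref{eqn: unipotent} applies. Now induct on the second variable with the first a generator, and then on the first variable.

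\emph{Every member of $\mathfrak S$ is tame.} For generators this is Proposition \ref{prop: line}(4). Again only cofibres need an argument. After iterating, we may assume that $u=z^N$ for $M'$ and $M''$. Write $Y'\to Y''\to Y\xrightarrow{\delta}\Sigma Y'$ for the image of the triangle under $\Gamma(-)\otimes\calO$. Both $u$ and $z^N$ are morphisms to this triangle from its $(-N)$-th twist. So $v=u(\theta)-z^N\colon Y(-N)\to Y$ is part of a morphism of triangles whose other components vanish. It follows that $v$ factors through $\delta(-N)$ and that $\delta\circ v=0$. Hence $v\cdot v=0$. If $p^a$ kills $Y$, then \eqref{eqn: u} gives
\[
u(\theta^{p^a})=(z^N+v)^{p^a}=z^{Np^a}.
\]

\emph{Every object of $\calN_\calC$ underlies a member of $\mathfrak S$.} By compatibility, any map between members of $\mathfrak S$ becomes $T$-fixed after iterating. Applying this to arbitrary maps and to idempotents shows that the underlying objects are closed under cofibres and retracts. They include the generators.

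Given $M$, choose $(M,\theta)\in\mathfrak S$. This pair is tame and compatible with itself, so a large iterate of $\theta$ satisfies (1) and (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: filtered}]
Put $\calD=\calC\otimes A$. We first show that
\begin{equation}\label{eqn: devissage}
\iota\colon\K(\calD)\ip\to\K(\calN_\calC)\ip
\end{equation}
is an equivalence. By \ref{K2}, applied to the $p$-nilpotent categories $\calC\otimes\bbS[\bbZ^r]$, it is enough to do so in degrees $\geq0$. Define $\Psi_N(M)=\cofib(w^N\colon H_NM\to H_0M)$. By \eqref{eqn: jets}, this functor has a finite filtration with quotients
\[
(\tau^jM)(-j)=\Sigma^{dj}M(-2j),\qquad 0\leq j<N.
\]
The category $\calN$ is closed under twists by Proposition \ref{prop: line}(3), so $\Psi_N$ is an exact endofunctor of $\calN$. We verify the hypotheses of Proposition \ref{prop: criterion}.

(1) Reducing Proposition \ref{prop: line}(4) modulo $z$ and using $\theta_0$ gives a natural cofibre sequence
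\[
\Sigma^{-d}\iota\Gamma(\tau M)\to\iota\Gamma M\to M/z.
\]
By additivity, $M\mapsto M/z$ sends $\K_*(\calN_\calC)$ into the image of $\iota$. Since $M/z$ is the cofibre of $M(-1)\to M$, the twist is the identity modulo this image. As $d$ is even, additivity now shows that $\Psi_N$ is multiplication by $N$ modulo this image.

(2) We have $S_q\calN_\calC\simeq\calN_{S_q\calC}$, compatibly with $\Gamma$ and $\Psi_N$, and $S_q\calC$ is $p$-nilpotent. So it suffices to consider a class $y\in\pi_*\K^\oplus(\calN_\calC)\ip$ with $\Gamma y=0$, for arbitrary $p$-nilpotent $\calC$. The class $y$ comes from $\add(M)$ for some $M$. Choose $N$ and $\theta$ for $M$ as in Proposition \ref{prop: periodicity}.

Let $\calE\subseteq\Fun([1],\calP_\calC)$ consist of the arrows with cofibre in $\calN_\calC$, and define $W,Z\colon\calN_\calC\to\calE$ by
\[
W(L)=\big(w^N\colon H_NL\to H_0L\big),\qquad Z(L)=\big(z^N\colon\Gamma L\otimes\calO(-N)\to\Gamma L\otimes\calO\big).
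\]
By Proposition \ref{prop: periodicity}(1), $\theta$ extends to a natural isomorphism $\id\to\tau^N$ on $\ho\add(M)$. By Proposition \ref{prop: periodicity}(2), the pair $(\Gamma\theta\otimes\calO(-N),\id)$ is then a natural isomorphism $Z\cong W$ of functors $\add(M)\to\Fun([1],\ho\calP_\calC)$. Corollary \ref{cor: arrows} gives $Wy=Zy$. Since $Z$ factors through $\Gamma$, we have $Zy=0$. Applying $\cofib\colon\calE\to\calN_\calC$ yields $\Psi_Ny=0$.

This proves that \eqref{eqn: devissage} is an equivalence. By Proposition \ref{prop: line}(1) and additivity, the functors $-\otimes\calO$ and $-\otimes\calO(-1)$ identify $\K(\calP_\calC)$ with $\K(\calD)\oplus\K(\calD)$. In these terms $\iota$ is the map $(1,-1)$, so the first summand maps by an equivalence to its cofibre. After inverting $p$, this cofibre is $\K(\calC\otimes B)\ip$, by \eqref{eqn: devissage} and Proposition \ref{prop: line}(2).
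\end{proof}

\subsection{Torsion Modules over Complex Bordism}

From here on $\MU$ is localised at $p$, which does not affect its tensor product with a $p$-nilpotent category. Write $\Lambda=\pi_*\MU=\bbZ_{(p)}[x_1,x_2,\dots]$, with $x_{p^i-1}=v_i$. Put $v_0=p$ and $I_n=(v_0,\dots,v_{n-1})$. Let $\Perf(\MU)_n$ be the thick subcategory generated by the Koszul module $\MU/(v_0,\dots,v_{n-1})$. The following is well known.

\begin{lem}\label{lem: koszul}
For $n\geq1$, the subcategories $\calC_n\otimes\MU$ and $\Perf(\MU)_n$ of $\Perf(\MU)$ coincide.
\end{lem}
\begin{proof}
The case $n=1$ is clear. For the inductive step, choose a generalised Moore spectrum $V$ of type $n$ with a self map $v$ inducing a power $v_n^k$ on $\MU_*V$ \cite{HS98}. Then $V$ generates $\calC_n$ and $V/v$ generates $\calC_{n+1}$.

The self maps $\MU\otimes v$ and $v_n^k$ of $U=\MU\otimes V$ commute. Their difference is $p$-power torsion and vanishes on $\pi_*U$. It is nilpotent, because $\pi_*U$ has finite projective dimension over $\Lambda$. So the two maps have the same $p^r$-th power for large $r$. The cofibres of a self map and of any of its powers have the same right orthogonal in the category of all modules, so they generate the same thick subcategory. Hence $\calC_{n+1}\otimes\MU$ is generated by $U/v_n$. By induction $U$ generates $\Perf(\MU)_n$, so $U/v_n$ generates $\Perf(\MU)_{n+1}$.
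\end{proof}

D\'evissage for modules over truncated Brown--Peterson spectra fails integrally \cite{ABG18}. After inverting $p$ we can recover it for $\MU$ by passing to a connective filtered model. The argument follows the pattern of \cite{BM08,BL14}, and the t-structure is of the kind used in \cite{GWX21}.

\begin{prop}\label{prop: MU}
For $n\geq1$ there is an equivalence $\K(\Perf(\MU)_n)\ip\simeq\K(\bbF_p)\ip$, and the map $\K(\Perf(\MU)_{n+1})\ip\to\K(\Perf(\MU)_n)\ip$ is nullhomotopic.
\end{prop}
\begin{proof}
Let $\fM$ be the filtered $\Einf$-ring with $\fM_j=\tau_{\geq-2j}\MU$, and put $M\langle i\rangle=\Sigma^{2i}M(i)$. The spectrum
\[
\map(\fM\langle i\rangle,\fM\langle j\rangle)=\Sigma^{2(j-i)}\tau_{\geq2(i-j)}\MU
\]
is connective, and reduction modulo $z$ is its truncation to $\pi_0=\Lambda_{2(i-j)}$. So if $\calA$ is the additive category of finite sums of the $\fM\langle i\rangle$, then base change $i^*\colon\Perf(\fM)\to\Perf(\gr\fM)$ is the functor $\Perf(\calA)\to\Perf(\ho\calA)$. Its target is the category of perfect complexes of evenly graded $\Lambda$-modules. The category of all $\fM$-modules has a t-structure whose heart is the category of such graded modules.

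We regard $v_j$ as a map $\fM\langle p^j-1\rangle\to\fM$. A subscript $n$ will denote the thick subcategory generated by the twists of the Koszul module on $v_0,\dots,v_{n-1}$. Put $\calM_n=\Perf(\fM)_n$ and $\calG_n=\Perf(\gr\fM)_n$. Let $\calM_n^z\subseteq\calM_n$ be the thick subcategory generated by the objects $M/z$. Inverting $z$ gives a Karoubi sequence
\begin{equation}\label{eqn: MU}
\calM_n^z\to\calM_n\to\Perf(\MU)_n.
\end{equation}

\emph{Step 1: $i^*\colon\K(\calM_n)\ip\to\K(\calG_n)\ip$ is an equivalence.} We prove this by induction on $n$, for all rings $\fM'$ obtained from $\fM$ by inverting finitely many $v_j$ with $j\geq1$. For each of them $\Perf(\fM')\to\Perf(\gr\fM')$ is again of the form $\Perf(\calA)\to\Perf(\ho\calA)$. So the case $n=1$ is Corollary \ref{cor: truncating}. The inductive step follows from the Karoubi sequence
\[
\Perf(\fM')_{n+1}\to\Perf(\fM')_n\to\Perf(\fM'[v_n^{-1}])_n
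\]
and its analogue for $\gr\fM'$.

\emph{Step 2: d\'evissage.} Let $\calG_n'$ be the category of perfect complexes of evenly graded $\Lambda/I_n$-modules. We claim that the restriction functors
\[
\calG_n'\to\calG_n\xrightarrow{\ i_*\ }\calM_n^z
\]
are equivalences on $\K$. The rings $\Lambda$ and $\Lambda/I_n$ are polynomial over $\bbZ_{(p)}$ and $\bbF_p$. So they are coherent, and finitely presented graded modules have finite resolutions by finitely generated projectives. Thus $\calG_n'$ has a bounded t-structure whose heart consists of the finitely presented graded $\Lambda/I_n$-modules.

The categories $\calG_n$ and $\calM_n^z$ are both generated by the twists of the object $\Lambda/I_n$ of the heart. By coherence, their objects are bounded, and their homotopy objects are finitely presented $I_n$-power torsion modules. Conversely, the $I_n$-adic filtration of such a module is finite and its quotients are finitely presented over $\Lambda/I_n$, so the module lies in both categories. Hence both have bounded t-structures with this heart. By \ref{K4} and Quillen's d\'evissage theorem \cite{Qui73}, the two functors are equivalences on $\K_{\geq0}$. The same argument applies after tensoring with $\bbS[\bbZ^r]$, which replaces $\Lambda$ by a Laurent polynomial ring over it. The claim follows by \ref{K2}.

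\emph{Step 3: conclusion.} The objects $(\Lambda/I_n)\langle j\rangle$, for $j\in\bbZ$, form a full exceptional sequence in $\calG_n'$ with endomorphism rings $\bbF_p$. Let $\kappa_n\colon\K(\bbF_p)\to\K(\calG_n)$ be induced by tensoring with $\Lambda/I_n$, and let $t$ be the map induced by $\langle1\rangle$. Additivity and Step 2 show that the maps $t^j\kappa_n$ give an equivalence $\bigoplus_{j\in\bbZ}\K(\bbF_p)\simeq\K(\calG_n)$.

By Lemma \ref{lem: base change}(1), the composite $i^*i_*$ induces $1-t^{-1}$. So Steps 1 and 2 turn \eqref{eqn: MU} into a cofibre sequence
\[
\K(\calG_n)\ip\xrightarrow{\ 1-t^{-1}\ }\K(\calG_n)\ip\xrightarrow{\ \rho_n\ }\K(\Perf(\MU)_n)\ip,
\]
compatible with the inclusions as $n$ varies. It follows that $\rho_n\kappa_n$ is an equivalence after inverting $p$, and that $\rho_nt\simeq\rho_n$.

Finally, $\Lambda/I_{n+1}$ is the cofibre of $v_n$ on $\Lambda/I_n$. So the image of $\kappa_{n+1}$ in $\K(\calG_n)$ is $(1-t^{p^n-1})\kappa_n$, and $\rho_n$ kills this map. The transition map is thus null after composing with the equivalence $\rho_{n+1}\kappa_{n+1}$.
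\end{proof}

\subsection{Proofs of Theorems \ref{thm: A} and \ref{thm: B}}\label{section: proofs}

\begin{proof}[Proof of Theorem \ref{thm: B}]
Let $X(m)$ be Ravenel's Thom spectrum of $\Omega\mathrm{SU}(m)\to\Omega\mathrm{SU}\simeq\mathrm{BU}$. These are $\Etwo$-rings with $X(1)=\bbS$ and colimit $\MU$; they are the rings used in the proof of the nilpotence theorem \cite{DHS88}. By \ref{K1} it suffices to show that $\calC\otimes X(m)\to\calC\otimes X(m+1)$ is an equivalence on $\K\ip$.

Put $A=X(m)$ and $d=2m$. Beardsley \cite{Bea19} proved that $X(m+1)$ is obtained from $A$ by attaching a single $\Eone$-$A$-algebra cell along a class $\chi\in\pi_{d-1}A$. That is, it is the pushout of $\Eone$-$A$-algebras
\[
A\xleftarrow{\ 0\ }\mathrm{Free}(\Sigma^{d-1}A)\xrightarrow{\ \chi\ }A.
\]
Let $\fB$ be the pushout of $\Eone$-algebras in filtered $A$-modules
\[
A\xleftarrow{\ 0\ }\mathrm{Free}(\Sigma^{d-1}A(-1))\xrightarrow{\ \chi z\ }A,
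\]
where $A$ now denotes the unit. Then $\fB$ vanishes in negative weights. The functors $\colim$ and $\gr$ are monoidal left adjoints, so they preserve this pushout. Hence $\colim\fB=X(m+1)$. Since $\chi z$ becomes null on associated gradeds, we also have
\[
\gr\fB\simeq\mathrm{Free}(\Sigma^dA(-1))\simeq A\otimes\bbS[b].
\]
Theorem \ref{thm: filtered} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: A}]
Theorem \ref{thm: B} and Lemma \ref{lem: koszul} give equivalences $\K(\calC_n)\ip\simeq\K(\Perf(\MU)_n)\ip$ which are compatible with the inclusions. Apply Proposition \ref{prop: MU}.
\end{proof}

\appendix

\section{The Projective Line of a Filtered Ring}\label{appendix: line}

Here we prove Proposition \ref{prop: line}. For a filtered ring $\fB$ put $G=\gr\fB$. Base change $i^*\colon\Perf(\fB)\to\Perf(G)$ has a right adjoint $i_*$, given by restriction, and $i_*i^*M=M/z$. Compact filtered spectra act on both categories. We call functors and natural transformations \mdef{linear} if they respect this action. The adjunction $i^*\dashv i_*$ is linear.

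\begin{lem}\label{lem: base change}\hfill
\begin{enumerate}
\item There is a linear cofibre sequence $\Sigma L(-1)\to i^*i_*L\to L$, whose second map is the counit.
\item The functor $i_*$ has right adjoint $M\mapsto\Sigma^{-1}(i^*M)(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Q=\mathbf 1/z$, an $\Einf$-algebra in $\Fil$, so that $G=\fB\otimes Q$. A module or bimodule over $Q$ which is concentrated in a single weight is determined by its underlying spectrum. Hence the fibre of the multiplication $Q\otimes Q\to Q$ is the bimodule $\Sigma Q(-1)$, and the dual of $Q$ is the module $\Sigma^{-1}Q(1)$. The first fact gives (1), since $i^*i_*L=L\otimes_Q(Q\otimes Q)$. The second gives (2), since coinduction is tensoring with the dual of $Q$.
\end{proof}

Now assume that $G\simeq A\otimes\bbS[b]$. The functor $\tau$ is tensoring with the invertible filtered spectrum $J=\Sigma^d\mathbf 1(-1)$.

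\begin{lem}\label{lem: b}
Multiplication by $b$ refines to a linear natural transformation $b\colon\tau\to\id$ on $\Perf(G)$.
\end{lem}
\begin{proof}
It suffices to refine $b$ to a map of bimodules $J\otimes\bbS[b]\to\bbS[b]$. Since $\bbS[b]$ is free on $J$, it is the cofibre of a map of free bimodules $\bbS[b]\otimes J\otimes\bbS[b]\to\bbS[b]\otimes\bbS[b]$. The only obstruction is therefore the commutator $(1-\sigma)b^2$, where $\sigma$ is the symmetry of $J\otimes J$. This has degree $(-1)^d=1$, so the obstruction vanishes.
\end{proof}

Let $k=\cofib(b\colon\tau G\to G)$, which is $A$ concentrated in weight $0$. We use the same names for $G$ and $k$ as $\fB$-modules.

\begin{lem}\label{lem: gorenstein}
In $\Perf(\fB)$ we have $\map(k(l),\fB)=0$ for $l\neq2$, and $\map(k(l),k(l'))=0$ for $l<l'$.
\end{lem}
\begin{proof}
By Lemma \ref{lem: base change}(2), the first spectrum is a shift of the fibre of $b\colon G_{1-l}\to\Sigma^{-d}G_{2-l}$. This map is an equivalence unless $l=2$. For the second claim, $k(l)$ is built from shifts of $\fB(l)$, $\fB(l-1)$ and $\fB(l-2)$. The spectrum $\map(\fB(j),k(l'))=k_{l'-j}$ vanishes unless $j=l'$.
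\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: line}]
Let $\calP$ and $\calP_\infty$ be the idempotent completed quotients of $\Perf(\fB)$ and $\Perf(G)$ by the thick subcategories generated by the $k(l)$. These subcategories are preserved by $i_*$, and by $i^*$ in view of Lemma \ref{lem: base change}(1). So the linear adjunction and the cofibre sequence of that lemma descend to the quotients. On $\calP_\infty$ the transformation $b$ is invertible. Let $\theta_0\colon\id\to\tau$ be its inverse. Let $\calO\in\calP$ be the image of $\fB$, and $X\otimes\calO$ the image of $X\otimes_A\fB$. Then $\iota X=i_*i^*(X\otimes\calO)$, so $\theta_0$ gives (3).

\emph{Proof of (1).} In the category of all $\fB$-modules, let $\fB\to\fB'$ be the localisation which kills the $k(l)$ with $l\geq2$. Its fibre lies in the localising subcategory generated by these objects, so it vanishes in weights $\geq-1$. By Lemma \ref{lem: gorenstein}, the compact objects $k(l)$ with $l\leq1$ admit no nonzero maps to shifts of $\fB$ or of this fibre. So $\fB'$ is the localisation of $\fB$ which kills all the $k(l)$. Consequently
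\[
\map_\calP(\calO,\calO)=\fB'_0=A,\qquad\map_\calP(\calO,\calO(-1))=\fB'_{-1}=0.
\]
By (3), every $(\calO/z)(j)$ is a shift of $\calO/z$. The cofibre sequences $\calO(j-1)\to\calO(j)\to(\calO/z)(j)$ then show that $\calO$ and $\calO(-1)$ generate $\calP$. So $\Gamma=\map_\calP(\calO,-)$ takes values in $\Perf(A)$. It is right adjoint to $-\otimes\calO$, which is fully faithful, and (1) follows.

\emph{Proof of (2).} The twists of $G$ generate the kernel of inverting $z$ on $\Perf(\fB)$, and the resulting Karoubi quotient is $\Perf(B)$. This kernel contains the $k(l)$, and its image in $\calP$ generates $\calN$.

\emph{Proof of (4).} Apply $\Gamma$ to the cofibre sequence $X\otimes\calO(-2)\to X\otimes\calO(-1)\to\Sigma^{-d}\tau\iota X$. Using (1) and (3), we obtain a natural equivalence
\[
\Gamma(X\otimes\calO(-2))\simeq\Sigma^{-d-1}X.
\]
By (1), the fibre of the counit $\Gamma M\otimes\calO\to M$ has the form $Y\otimes\calO(-1)$, with $Y$ an exact functor of $M$. Twisting this fibre sequence by $-1$ and applying $\Gamma$ gives $\Sigma^{-d-1}Y\simeq\Sigma^{-1}\Gamma(M(-1))$. So $Y\simeq\Gamma(\tau M)$, which is the required sequence.

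For $M=\iota X$ the counit is the quotient map $X\otimes\calO\to\iota X$, whose fibre is $z$. As $-\otimes\calO(-1)$ is fully faithful, it follows that
\[
w\circ(\Gamma\theta_0\otimes\calO(-1))\simeq z\circ(\psi_X\otimes\calO(-1))
\]
for a natural automorphism $\psi$ of the identity functor of $\Perf(A)$. Replace $w$ by its composite with $\psi^{-1}_{\Gamma(\tau M)}\otimes\calO(-1)$. By naturality of $\psi$ along $\Gamma\theta_0$, the left side then becomes $z$.

\emph{Proof of (5).} Let $L,L'\in\calC\otimes\calP_\infty$. Adjunction and Lemma \ref{lem: base change}(1) give an exact sequence
\[
[L,L']\xrightarrow{\ i_*\ }[i_*L,i_*L']\xrightarrow{\ f\mapsto f^\sharp\ }[\Sigma L(-1),L'],
\]
natural in $L$ and $L'$. Since $\theta_0$ is natural on $\calC\otimes\calP_\infty$, the map $T$ is the identity on the image of $i_*$. All the functors and transformations involved are linear, so they commute with $\tau$ and with $\Sigma(-)(-1)$. This gives the first equality in
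\[
(Tf)^\sharp=\theta_{0,L'}^{-1}\circ\tau(f^\sharp)\circ\theta_{0,\Sigma L(-1)}=f^\sharp,
\]
and the second is again naturality. So $(T-1)f$ lies in the image of $i_*$, and $(T-1)^2f=0$. Now take $L=i^*(X\otimes\calO)$ and $L'=i^*(Y\otimes\calO)$.
\end{proof}

\end{document}
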